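\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmd}[thm]{Reminder}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\def\fa{{\mathfrak a}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fr{{\mathfrak r}}
\def\cO{{\mathcal O}}

\begin{document}

\title{UNIFORM TIGHT CLOSURE TEST EXPONENTS IN EXCELLENT RINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A35, 13D45, 13F40; Secondary 13D05, 14H60}
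\keywords{Tight closure, test exponent, test element, excellent ring,
parameter ideal, phantom projective dimension, Frobenius closure.}

\begin{abstract}
Sharp proved that, in an equidimensional excellent local ring $R$ of
characteristic $p$, each $c\in R^\circ$ has one tight closure test exponent
that serves for all parameter ideals. We show that $R$ need not be local, and
that the same exponent serves for all modules of finite phantom projective
dimension. No $F$-finiteness, dualizing complex or test element is assumed;
indeed, the method proves that every reduced excellent ring of characteristic
$p$ has a completely stable test element.

For reduced local rings we determine the least exponent, as a function of $c$,
up to a bounded factor. We also show that equidimensionality cannot be omitted,
and that the analogous statement for Frobenius closure fails in a normal local
domain. The latter answers a question of Katzman and Sharp.
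\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\sc Introduction}

In what follows, $R$ is a commutative Noetherian ring of prime characteristic
$p$, the letter $q$ stands for a power of $p$, and $R^\circ$ is the set of
elements that lie in no minimal prime. A \emph{parameter ideal} is a proper
ideal of height $n$ that has $n$ generators, for some $n\ge0$. For an element
$z$ of a finitely generated module $M$, we write $z^{p^e}$ for its image in the
Frobenius pull-back $F^e(M)$. The tight closure $0^*_M$ consists of the $z$ for
which some $c\in R^\circ$ kills $z^q$ for all large $q$ \cite{HH90}. A
\emph{test element} is a $c\in R^\circ$ that does this for all $M$, all
$z\in0^*_M$ and all $q$. It is \emph{completely stable} if it is a test element
for each completed local ring $\widehat{R_Q}$.

Let $c\in R^\circ$. We call $p^{e_0}$ a \emph{test exponent for $c$, $M$} if
\[
 z\in M,\quad cz^{p^e}=0\ \text{ for some } e\ge e_0
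 \qquad\Longrightarrow\qquad z\in0^*_M .
\]
For an ideal $\fa$ one takes $M=R/\fa$. The notion is due to Hochster and Huneke
\cite{HH00}, who required $c$ to be a test element. By the example of Brenner
and Monsky \cite{BM}, test exponents do not exist for all ideals.

Sharp \cite[Theorem 2.3]{Sh} found, for each $c\in R^\circ$ in an
equidimensional excellent \emph{local} ring, a test exponent common to all
parameter ideals. In his non-local result \cite[Theorem 2.5]{Sh}, the exponent
depends on the ideal. Hochster and Yao \cite{HY12} gave another proof of the
local theorem, treated perfect modules over Cohen--Macaulay local rings, and
raised the problem for all modules of finite phantom projective dimension.
Global bounds for the related Hartshorne--Speiser--Lyubeznik numbers have been
obtained for rings that are $F$-finite or essentially of finite type over an
excellent local ring; see \cite{Mu,KMPS}.

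Our main result, Theorem \ref{main}, is the following.
\begin{quote}\em
If $R$ is locally equidimensional and excellent, and $c\in R^\circ$, then one
power of $p$ is a test exponent for $c$, $M$ for every finitely generated
module $M$ of finite phantom projective dimension. In particular, it serves for
all parameter ideals and all modules of finite projective dimension.
\end{quote}
The Krull dimension of $R$ may be infinite. In this generality even the
existence of test elements has, to our knowledge, been open (see \cite{DEST}
for the known cases), and we prove it in Theorem \ref{testel}.

Two ideas come from work of Hochster and Yao. The first is to study Frobenius
on the generic part of each closed subset of $\Spec R$ by means of local
duality. They did this for purity exponents in \cite{HY25} (see also
\cite{LM}), and Lemmas \ref{dual}--\ref{inj} are in that spirit. We need to
control the whole kernel of a Frobenius map, and not only whether it vanishes;
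this is the role of Lemma \ref{finite} and Theorem \ref{key}. The second idea is
to embed modules in sums of quotients by parameter ideals. They did this for
modules of finite projective dimension in \cite{HYe}, and announced in
\cite{HYa} a weak version for finite phantom projective dimension, under
additional assumptions and after a finite extension of the ring. Lemma
\ref{embed} is a version for complexes that needs neither.

Hochster and Huneke also asked for effective test exponents
\cite[Discussion 5.1]{HH00}. In \S3 we show that, for a reduced local ring as
above, the least uniform exponent is comparable to the order of vanishing of
$c$. We do not compute the constants of comparison, which depend only on $R$.

In \S4 we disprove two further extensions. Sharp's theorem fails without
equidimensionality; our example has characteristic $2$. Its analogue for
Frobenius closure fails in every characteristic. That analogue was proved for
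Cohen--Macaulay rings by Katzman and Sharp \cite{KS}, who asked about the
general case. For the later positive results see \cite{HKSY,HQ,MM}.

\section{\sc Kernels of Frobenius on top local cohomology}

\begin{ntn}\label{ntn}
In this section $R$ is an excellent domain. For a prime $Q$ and a module or
complex $X$, put $H_Q(X)=H^{\height Q}_{QR_Q}(X_Q)$. Frobenius makes $H_Q(R)$ a
left module over the skew polynomial ring $R[x,f]$, in which $xr=r^px$. For a
homogeneous element $\theta=ax^e$, let $\ker_Q\theta$ be its kernel on $H_Q(R)$.
With $q=p^e$, this is the kernel of the map $H_Q(R)\to H_Q(R^{1/q})$ induced by
$1\mapsto a^{1/q}$. The ring $R^{1/q}$ is isomorphic to $R$, but need not be a
finitely generated $R$-module.

Fix a prime $P$ of height $h$, and put $D=R/P$. A statement holds for
\emph{almost all $Q$} if, for some $g\notin P$, it holds for all primes
$Q\supseteq P$ with $g\notin Q$. To \emph{shrink} is to replace $R$ by such an
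$R_g$. After shrinking, $D$ is regular and $P=\sqrt{(y_1,\dots,y_h)}$. After
further shrinking, any given finitely generated module killed by a power of $P$
has a finite filtration with all factors equal to $D$.

For $Q\supseteq P$ put $s=\dim D_Q$, so that $\height Q=h+s$. On $P$-power
torsion modules, the functor $\Lambda_Q(Z)=H^s_{QR_Q}(Z_Q)$ is right exact, and
the higher local cohomology functors vanish. Hence
\[
 H_Q(X)=\Lambda_Q\bigl(H^h_P(X)\bigr)
\]
naturally, for every module $X$, and for every bounded complex $X$ with
$H^i_P(X)=0$ for $i>h$.
\end{ntn}

\begin{lem}\label{dual}
Let $\alpha:X\to Y$ and $\alpha':X\to Y'$ be morphisms in the bounded derived
category of finitely generated $R$-modules.
\begin{enumerate}
\item[(i)] If $\ker H_P(\alpha)\subseteq\ker H_P(\alpha')$, then
$\ker H_Q(\alpha)\subseteq\ker H_Q(\alpha')$ for almost all $Q$.
\item[(ii)] For almost all $Q$, the socle of the image of $H_Q(\alpha)$ has
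dimension at most that of the socle of the image of $H_P(\alpha)$.
\item[(iii)] If $b\in R$ lies in the trace ideal of the canonical module of
$\widehat{R_P}$, then the same is true for $\widehat{R_Q}$, for almost all $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
An excellent henselian local ring has the approximation property \cite{Po}, and
hence a dualizing complex \cite{Hi}. Represent a dualizing complex of the
henselization of $R_P$ by a bounded complex of finitely generated modules. It
descends to such a complex $\Omega$ over an \'etale $R$-algebra $R_1$. After
localizing $R$ and $R_1$, we may assume that $R_1/PR_1=D$. Each $Q\supseteq P$
then lies under just one prime $Q_1$ of $R_1$, and $R_Q$ and $(R_1)_{Q_1}$ have
the same completion. Shift $\Omega$ so that $\RHom_{R_1}(D,\Omega)$ becomes
$k(P)[-h]$ at $P_1$.

We claim that $\RHom_{R_1}(D,\Omega)\cong D[-h]$ after shrinking. Let $K$ be the
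Koszul complex of $y_1,\dots,y_h$ over $R_1$, and let $K'\to K\to D$ be an exact
triangle. Choose $n>2h$ with $\Ext^i(K,\Omega)=0$ for $i>n$. Shrink so that the
homology modules of $K'$, which lie in degrees $0,\dots,h$, are filtered by
copies of $D$. Shrink again so that, for $i\le n$, the module $\Ext^i(D,\Omega)$
is $D$ when $i=h$ and zero otherwise. For $i>n$, it is a quotient of
$\Ext^{i-1}(K',\Omega)$, which vanishes if $\Ext^j(D,\Omega)=0$ for
$i-1-h\le j\le i-1$. The claim follows by induction on $i$.

As $D_Q$ is regular, it follows that
$\RHom(k(Q),\Omega_{Q_1})\cong k(Q)[-h-s]$. Thus $\Omega_{Q_1}$ is a dualizing
complex \cite[V.3.4]{Ha}. By local duality, $H_Q(X)$ is naturally the Matlis
dual of the localization at $Q_1$ of the finitely generated $R_1$-module
$X^\dagger=\Ext^0_{R_1}(X\otimes_RR_1,\Omega)$.

Let $N,N'\subseteq X^\dagger$ be the images of $Y^\dagger$ and $Y'^\dagger$. The
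inclusion in (i) says that $N'_{Q_1}\subseteq N_{Q_1}$. The dimension in (ii) is
the number of generators of $N_{Q_1}$. The condition in (iii) says that $b$ lies
in the trace ideal of $R^\dagger$ at $Q_1$. Such inclusions and upper bounds
extend from $P_1$ to a neighbourhood of $P_1$.
\end{proof}

\begin{lem}\label{pure}
Let $Z$ be a finitely generated $R^{1/q}$-module killed by a power of $P$, and
let $Y$ be a finitely generated $R$-submodule of $Z$. Then
$\Lambda_Q(Y)\to\Lambda_Q(Z)$ is injective for almost all $Q$.
\end{lem}

\begin{proof}
It is enough to show that $H^i_{QR_Q}((Z/Y)_Q)=0$ for $i<s$. After shrinking,
$Z$ has a finite filtration with factors $D^{1/q}$. The induced filtration of
$Z/Y$ has factors $D^{1/q}/Y'$, where each $Y'$ is a finitely generated
$D$-submodule. So it suffices to make each of these factors flat over $D$.

The ring $D'=D[Y']\subseteq D^{1/q}$ is finite over $D$. By excellence, we can
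shrink so that $D'$ is regular, and so that $D'$ and $D'/Y'$ are free over $D$.
Now $D'\subseteq D^{1/q}$ is an integral extension of regular domains, and so
is faithfully flat \cite[Theorem 23.1]{Ma}. Therefore $D^{1/q}/D'$ is flat over
$D'$, and hence over $D$. It follows that $D^{1/q}/Y'$ is flat over $D$.
\end{proof}

\begin{lem}\label{inj}
Let $W=R^{1/q}$, and let $Y$ be a finitely generated $R$-submodule of
$H^h_P(W)$. Then $\Lambda_Q(Y)\to H_Q(W)$ is injective for almost all $Q$.
\end{lem}

\begin{proof}
Let $X$ be the cohomological Koszul complex of $y_1^n,\dots,y_h^n$ on $W$, in
degrees $0,\dots,h$, and let $Z$ be the image of $H^h(X)$ in $H^h_P(W)$. Take
$n$ so large that $Y\subseteq Z$. The natural maps $X\to W$ and $X\to Z[-h]$
induce a factorization
\[
 H_Q(X)\twoheadrightarrow\Lambda_Q(Z)\longrightarrow H_Q(W).
\]
The second arrow is injective when $Q=P$. By Lemma \ref{dual}(i), applied over
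the ring $W$, it is injective for almost all $Q$. Now use Lemma \ref{pure}.
\end{proof}

The next lemma replaces $R^{1/q}$ by a finitely generated module at one prime.
The use of the relative Frobenius map is suggested by \cite{KLZ}, and the
reduction to a module of finite length by \cite{HL}.

\begin{lem}\label{finite}
Suppose that $(R,\fm)$ is local, and let $w\in W=R^{1/q}$. There is a finitely
generated $R$-submodule $T$ of $W$, containing $w$, such that the maps
$H_\fm(R)\to H_\fm(T)$ and $H_\fm(R)\to H_\fm(W)$ induced by $1\mapsto w$ have
the same kernel.
\end{lem}

\begin{proof}
The completion $S$ of $R$ is reduced, and is finite over a complete regular
local subring $(A,\fn)$. For $\fr\in\Spec A$, let $E_\fr$ be the injective hull
of $A/\fr$. For a finitely generated $A$-module $X$, we have
$X\otimes_AE_\fr=\Hom_A(\Hom_A(X,A),E_\fr)$. Put $\omega=\Hom_A(S,A)$, and for
an $A$-submodule $N\subseteq\omega$ put
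\[
 K_\fr(N)=\Hom_A(\omega/N,E_\fr)\subseteq S\otimes_AE_\fr .
\]
For each finitely generated $T\ni w$, let $N_T$ be the image of
$\Hom_A(T\otimes_RS,A)$ in $\omega$. Then $K_\fr(N_T)$ is the kernel of
$S\otimes_AE_\fr\to(T\otimes_RS)\otimes_AE_\fr$. So the directed union
$K_\fr=\bigcup_TK_\fr(N_T)$ is the kernel of the map to
$(W\otimes_RS)\otimes_AE_\fr$. Since $H_\fm(X)=(X\otimes_RS)\otimes_AE_\fn$ for
every $R$-module $X$, we have to find $T$ with $K_\fn=K_\fn(N_T)$.

The map $R\to S$ is regular. By the theorem of Radu and Andr\'e \cite{Rad,An},
$W\otimes_RS\to S^{1/q}$ is therefore faithfully flat, and so is pure over $A$.
Hence $K_\fr$ is also the kernel of $S\otimes_AE_\fr\to S^{1/q}\otimes_AE_\fr$.

The ring $A'=A^{1/q}$ is flat over $A$, and $S^{1/q}$ is finite over $A'$.
Moreover $E'_\fr=E_\fr\otimes_AA'$ is the injective hull of $A'/\fr^{1/q}$, as
both are top local cohomology modules. Consider the $A'$-linear map
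$S\otimes_AA'\to S^{1/q}$ given by $u\otimes a\mapsto uaw$, and let
$N'\subseteq\omega\otimes_AA'$ be the image of its $A'$-dual. After tensoring
this map with $E'_\fr$ over $A'$, its kernel is
$\Hom_{A'}((\omega\otimes A')/N',E'_\fr)$. On the other hand,
$K_\fr(N)\otimes A'=\Hom_{A'}((\omega/N)\otimes A',E'_\fr)$. Consequently
\begin{equation}\label{crit}
 K_\fr(N)\subseteq K_\fr\iff N'_\fr\subseteq(N\otimes_AA')_\fr .
\end{equation}

By Matlis duality, $K_\fn=K_\fn(N)$ for some $N$, and $N\subseteq N_T$ for all
$T$. Applying \eqref{crit} first at $\fn$ and then at $\fr$, we get
$K_\fr(N)\subseteq K_\fr$ for every $\fr$. Choose $T$ for which the closed set
$\Supp_A(N_T/N)$ is minimal. Suppose that this set has a minimal prime $\fr$.
Then $K_\fr(N)/K_\fr(N_T)=\Hom_A(N_T/N,E_\fr)$ has finite length over $A_\fr$.
Hence $K_\fr(N)\subseteq K_\fr(N_{T'})$ for some $T'\supseteq T$, and so
$(N_{T'}/N)_\fr=0$. This contradicts the choice of $T$. Therefore $N_T=N$.
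\end{proof}

Both the main theorem and the existence of test elements rest on the following
result.

\begin{thm}\label{key}
Let $\theta,\theta'\in R[x,f]$ be homogeneous. If
$\ker_P\theta\subseteq\ker_P\theta'$, then
$\ker_Q\theta\subseteq\ker_Q\theta'$ for almost all $Q$.
\end{thm}

\begin{proof}
Write $\theta=ax^e$, $q=p^e$ and $W=R^{1/q}$. By Lemma \ref{finite} for $R_P$,
there is a finitely generated $R$-submodule $T\subseteq W$, containing
$a^{1/q}$, such that $\ker_P\theta=\ker(H_P(R)\to H_P(T))$. We show that
\begin{equation}\label{coh}
 \ker_Q\theta=\ker\bigl(H_Q(R)\to H_Q(T)\bigr)\quad\text{for almost all }Q.
\end{equation}
The theorem then follows from \eqref{coh}, its counterpart for $\theta'$, and
Lemma \ref{dual}(i).

Let $G$ be the image of $H^h_P(R)\to H^h_P(T)$, and let $G(Q)$ be the image of
$H_Q(R)\to H_Q(T)$. By right exactness, $G(Q)$ is also the image of
$\Lambda_Q(G)$. We must prove that $G(Q)\to H_Q(W)$ is injective, and we know
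this for $G(P)=G_P$.

Let $\rho$ be the dimension of the socle of $G_P$. Choose a finitely generated
submodule $Y\subseteq G$ such that $Y_P$ is this socle. After shrinking,
$Y\cong D^\rho$ and $Y\to H^h_P(W)$ is injective. By Lemma \ref{inj}, the
composite
\[
 \Lambda_Q(Y)\longrightarrow G(Q)\longrightarrow H_Q(W)
\]
is injective for almost all $Q$. As $D_Q$ is regular, $\Lambda_Q(Y)$ has a socle
of dimension $\rho$. By Lemma \ref{dual}(ii), the socle of $G(Q)$ has dimension
at most $\rho$ for almost all $Q$, and so it lies in the image of
$\Lambda_Q(Y)$. Thus $G(Q)\to H_Q(W)$ is injective on the socle of the Artinian
$R_Q$-module $G(Q)$, and is therefore injective.
\end{proof}

\begin{rmd}\label{sharp}
Let $0\ne c\in R$. The \emph{HSL-number} $m(Q)$ is the least $m$ with
$\ker_Qx^m=\ker_Qx^{m+1}$. For $m\ge m(Q)$, the modules $\ker_Q(x^mcx^i)$ do not
depend on $m$, and they decrease as $i$ grows. The \emph{stability index} $v(Q)$
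is the least $i$ with $\ker_Q(x^mcx^i)=\ker_Q(x^mcx^{i+1})$. Both numbers are
finite \cite[Theorems 1.7 and 1.11]{Sh}. Sharp's theorem
\cite[Theorem 2.3]{Sh} says that $p^{m(Q)+v(Q)}$ is a test exponent for $c$ and
all parameter ideals of $R_Q$. (For $Q=0$ this is trivial.)
\end{rmd}

\begin{cor}\label{bounded}
The functions $m$ and $v$ are bounded on $\Spec R$.
\end{cor}

\begin{proof}
Put $m=m(P)$ and $v=v(P)$. Apply Theorem \ref{key} to the pair $x^{m+1}$, $x^m$
and to the pair $x^mcx^v$, $x^mcx^{v+1}$. It shows that $m(Q)\le m$ and
$v(Q)\le v$ for almost all $Q$. So each irreducible closed subset of $\Spec R$
has a non-empty open subset on which both functions are bounded. Noetherian
induction completes the proof.
\end{proof}

\section{\sc Applications to test exponents and test elements}

\begin{rmd}\label{plus}
For a domain $R$, let $R^+$ be its integral closure in an algebraic closure of
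its fraction field. We use the following facts.
\begin{enumerate}
\item[(i)] An element of a finitely generated module $M$ lies in $0^*_M$ if and
only if it does so modulo each minimal prime of $R$. Over a domain, the kernel
of $M\to M\otimes R^+$ lies in $0^*_M$. See \cite{HH90,HH94}.
\item[(ii)] If $R$ is an excellent domain, then $\fa^*=\fa R^+\cap R$ for each
parameter ideal $\fa$ \cite{Sm}, and $H^i_{QR_Q}(R^+_Q)=0$ for $i<\height Q$
\cite{HH92}.
\item[(iii)] If $R$ is locally equidimensional and excellent, and
$\fp\subseteq Q$ with $\fp$ minimal, then $\height Q/\fp=\height Q$. So a
parameter ideal becomes a parameter ideal, or the unit ideal, in $R/\fp$.
\end{enumerate}
\end{rmd}

\begin{thm}\label{ideals}
Let $R$ be locally equidimensional and excellent, and let $c\in R^\circ$. Some
power of $p$ is a test exponent for $c$ and all parameter ideals of $R$.
\end{thm}

\begin{proof}
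By \ref{plus}(i),(iii), we may assume that $R$ is a domain. By Corollary
\ref{bounded}, there is an $e_0$ with $e_0\ge m(Q)+v(Q)$ for all $Q$. Suppose
that $\fa$ is a parameter ideal and $cr^{p^e}\in\fa^{[p^e]}$, where $e\ge e_0$.
For each prime $Q\supseteq\fa$, \ref{sharp} and \ref{plus}(ii) give
$r\in(\fa R_Q)^*\subseteq\fa R^+_Q$. Hence $r\in\fa R^+$, and so $r\in\fa^*$.
\end{proof}

\begin{defi}\label{adm}
Let $L$ be a bounded complex of finitely generated projective modules in
homological degrees $\ge0$. Call $L$ \emph{admissible} if
$H_i(L\otimes k(Q))=0$ for all primes $Q$ and all $i>\height Q$. Equivalently,
the minimal free complex homotopy equivalent to $L_Q$ has length at most
$\height Q$, for all $Q$.

A module has \emph{finite phantom projective dimension} if it is $H_0(L)$ for a
bounded complex $L$ of finitely generated projective modules in degrees $\ge0$
such that, in each $F^e(L)$, the cycles of positive degree lie in the tight
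closure of the boundaries. Such an $L$ is admissible. Indeed, by
\cite[Theorem (9.8)]{HH90}, the minimal complex at $Q$ satisfies the standard
rank and height conditions modulo nilpotents. If its length is $n>0$, the
maximal minors of its last map therefore generate a proper ideal of height at
least $n$.
\end{defi}

\begin{lem}\label{acyclic}
If $R$ is an excellent domain and $L$ is admissible, then $H_i(L\otimes R^+)=0$
for all $i>0$.
\end{lem}

\begin{proof}
If not, choose a prime $Q$ of least height in the union of the supports of these
modules, and localize at $Q$. Let $i>0$ be largest with
$H_i(L\otimes R^+)\ne0$. This module is $Q$-power torsion, so
$H^{-i}_Q(L\otimes R^+)\neq0$. But $L$ can be taken to have length at most
$\height Q$, and the local cohomology of $R^+$ lies in degree $\height Q$ only.
So $L\otimes R^+$ has no local cohomology in negative degrees, a contradiction.
\end{proof}

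\begin{lem}\label{embed}
Let $L$ be an admissible complex over a Noetherian ring $R$. There is a chain
map $L\to K$ with admissible mapping cone, where $K$ is a finite direct sum of
Koszul complexes $K(a_1,\dots,a_n)$ with $\height(a_1,\dots,a_n)=n$.
\end{lem}

\begin{proof}
We write $\Hom$ for morphisms in the homotopy category. Put $C^i=\Hom(L,R[i])$.
Let $Y_0=\Spec R$, and let $Y_i=\bigcup_{l\ge i}\Supp C^l$ for $i>0$. These sets
are closed, and every prime in $Y_i$ has height at least $i$.

Fix $n\ge0$ and $\gamma\in C^n$. We construct $a_1,\dots,a_n$ so that, for
$0\le j\le n$ and with $K_j=K(a_1,\dots,a_j)$:
\begin{enumerate}
\item[(a)] $\gamma$ factors through a map $\gamma_j:L\to K_j[n-j]$;
\item[(b)] for $0\le i\le n-j$, every prime in $V(a_1,\dots,a_j)\cap Y_i$ has
height at least $i+j$.
\end{enumerate}
For $j=0$ take $\gamma_0=\gamma$. Suppose that (a) and (b) hold for some $j<n$.
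The complex $K_j[n-j]$ lies in degrees $\ge n-j$, so the finitely generated
module $\Hom(L,K_j[n-j])$ is supported in $V(a_1,\dots,a_j)\cap Y_{n-j}$. By
(b), the annihilator of $\gamma_j$ lies in no prime of height less than $n$. For
$i<n-j$, the primes of height exactly $i+j$ in $V(a_1,\dots,a_j)\cap Y_i$ are
minimal in that set, and so are finite in number. Choose $a_{j+1}$ that kills
$\gamma_j$ and lies in none of them. Then (b) holds for $j+1$. So does (a),
because of the exact triangle
\[
 K_{j+1}[n-j-1]\longrightarrow K_j[n-j]
 \xrightarrow{\ \pm a_{j+1}\ }K_j[n-j].
\]

Thus $\gamma$ factors through $K(a_1,\dots,a_n)$. By (b) with $i=0$, the ideal
$(a_1,\dots,a_n)$ has height $n$ or is $R$. In the latter case the Koszul
complex is contractible, and we discard it. Let $K$ be the direct sum of the
complexes so obtained, as $\gamma$ runs through finite generating sets of all
the non-zero $C^n$. Then $K$ is admissible.

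If $\height Q=n$, then $C^n\otimes k(Q)$ is dual to $H_n(L\otimes k(Q))$, because
the minimal complex at $Q$ has length at most $n$. As the generators of $C^n$
factor through $K$, the map $H_n(L\otimes k(Q))\to H_n(K\otimes k(Q))$ is
injective. The long exact homology sequence now shows that the cone is
admissible.
\end{proof}

\begin{thm}\label{main}
Let $R$ be locally equidimensional and excellent, and let $c\in R^\circ$. There
is an $e_0$ such that $p^{e_0}$ is a test exponent for $c$, $H_0(L)$ for every
admissible complex $L$, and hence for $c$ and every module of finite phantom
projective dimension. Any $e_0$ that serves for all parameter ideals has this
property.
\end{thm}

\begin{proof}
Take any $e_0$ as in Theorem \ref{ideals}, and put $M=H_0(L)$. Lemma \ref{embed}
gives a map $M\to H_0(K)=\bigoplus_jR/\fa_j$, where the $\fa_j$ are parameter
ideals. Suppose that $z\in M$ and $cz^{p^e}=0$, where $e\ge e_0$. Let the $r_j$
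represent the components of the image of $z$. Then
$cr_j^{p^e}\in\fa_j^{[p^e]}$, and so $r_j\in\fa_j^*$.

Let $\fp$ be a minimal prime, and put $B=(R/\fp)^+$. By \ref{plus}, we have
$r_j\in\fa_jB$, and the cone of $L\to K$ remains admissible over $R/\fp$. Lemma
\ref{acyclic} then shows that $M\otimes B\to\bigoplus_jB/\fa_jB$ is injective.
Hence $z$ maps to zero in $M\otimes B$. As this holds for all $\fp$, we conclude
that $z\in0^*_M$.
\end{proof}

For a single equation to decide membership of $0^*_M$ in both directions, $c$
should be a test element. Hochster and Huneke proved the next theorem for
algebras of finite type over an excellent local ring
\cite[Theorem (6.1)]{HH94}. We use their result for local rings.

\begin{thm}\label{testel}
Let $R$ be reduced and excellent, and let $c\in R^\circ$ be such that $R_c$ is
regular. Then some power of $c$ is a completely stable test element. In
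particular, every reduced excellent ring of characteristic $p$ has a completely
stable test element.
\end{thm}

\begin{proof}
We first find an $l$ such that, for every prime $Q$ and with $S=\widehat{R_Q}$,
\begin{equation}\label{phi}
 \text{there is an $S$-linear map }\phi:S^{1/p}\to S\text{ with }\phi(1)=c^l.
\end{equation}
A power of $c$ multiplies $\prod_{\fp\text{ minimal}}R/\fp$ into $R$, so for this
we may assume that $R$ is a domain. By Noetherian induction, it is enough to fix
$P$ and to find an $l$ that serves for almost all $Q$.

Let $c^i$ be a test element for $R_P$. Each element of $\ker_Px$ is represented
by an element of the Frobenius closure of a parameter ideal of $R_P$, and so
$\ker_Px\subseteq\ker_Pc^i$. The canonical module of $\widehat{R_P}$ is
invertible away from $V(c)$, so its trace ideal contains some $c^j$. By Theorem
\ref{key} and Lemma \ref{dual}(iii), both statements hold for almost all $Q$.

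For such a $Q$, let $E$ be the injective hull of the residue field of $S$. Put
$H=H_Q(R)$, so that $\omega=\Hom_S(H,E)$ is the canonical module of $S$. For
$\lambda\in\omega$, the map $c^i\lambda$ vanishes on the kernel of
$H\to H\otimes_SS^{1/p}$. It therefore extends to an element of
\[
 \Hom_S(H\otimes_SS^{1/p},E)=\Hom_S(S^{1/p},\omega)
\]
that sends $1$ to $c^i\lambda$. Since $c^j$ is a sum of elements $\mu(\lambda)$
with $\mu\in\Hom_S(\omega,S)$, we obtain \eqref{phi} with $l=i+j$.

Now let $Q$ be any prime, let $M$ be a finitely generated $S$-module, and let
$z\in0^*_M$. Some power of $c$ is a test element for $S$, so there is a least
$n\ge0$ such that $c^nz^q=0$ for all $q$. Then $(c^{\lceil n/p\rceil}z^q)^p=0$,
and \eqref{phi} gives $c^{l+\lceil n/p\rceil}z^q=0$ for all $q$. Thus
$n\le l+(n+1)/2$, that is, $n\le2l+1$. So $c^{2l+1}$ is a test element for every
$\widehat{R_Q}$, and hence also for $R$ \cite[Proposition (8.13)]{HH90}.

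Finally, an element $c$ as in the statement exists, because the regular locus is
open and contains the minimal primes.
\end{proof}

\section{\sc The size of the least test exponent}

\begin{ntn}
Let $(R,\fm)$ be an equidimensional excellent local ring of positive dimension,
and let $c\in R^\circ$. Write $q_R(c)$ for the least test exponent for $c$ and
all parameter ideals. By Theorem \ref{main}, it also serves for all modules of
finite phantom projective dimension. For a local ring $S$, let $\ord_S$ be the
order function of its maximal ideal. Put
$\nu(c)=\max_\fp\ord_{\widehat R/\fp}(c)$, where $\fp$ runs through the minimal
primes of $\widehat R$.
\end{ntn}

The upper bound below uses the discriminant method of \cite[\S6]{HH90}. Related
estimates appear in \cite{Ab,Sa}.

\begin{thm}\label{size}
There is a constant $C>0$, depending only on $R$, such that
$q_R(c)\le C(1+\nu(c))$ for all $c\in R^\circ$. If $R$ is reduced, then $C$ can
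be chosen so that
\[
 C^{-1}(1+\nu(c))\le q_R(c)\le C(1+\nu(c))\qquad\text{for all }c\in R^\circ .
\]
\end{thm}

\begin{proof}
The ring $R$ has a completely stable weak test element
\cite[Theorem (6.1)]{HH94}, so $(\fa\widehat R)^*\cap R=\fa^*$ for all ideals
$\fa$. Also, $\widehat R$ is equidimensional. For the upper bound we may
therefore replace $R$ by a complete local domain $\widehat R/\fp$.

By the Cohen--Gabber theorem \cite{GO}, $R$ is then finite and generically
separable over a complete regular local ring $(A,\fn)$. By
\cite[(6.4), (6.5)]{HH90}, there is a non-zero $\Delta\in A$ with
\[
 \Delta R^{1/q}\subseteq A^{1/q}[R]\cong A^{1/q}\otimes_AR\quad\text{for all }q.
\]
Let $a\in A\cap cR$ be the norm of $c$, and let $q$ be the least power of $p$
that exceeds $\ord_Aa$. Then $a^{1/q}\notin\fn A^{1/q}$. As $A^{1/q}$ is flat
over $A$, the map $A\to A^{1/q}$ with $1\mapsto a^{1/q}$ is pure.

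Suppose that $\fa$ is a parameter ideal and $cr^{qq'}\in\fa^{[qq']}$, where
$q'\ge q_R(\Delta)$. Then $a^{1/q}r^{q'}\in\fa^{[q']}R^{1/q}$, and so
$a^{1/q}\Delta r^{q'}\in\fa^{[q']}(A^{1/q}\otimes_AR)$. By purity,
$\Delta r^{q'}\in\fa^{[q']}$, whence $r\in\fa^*$. This proves that
\[
 q_R(c)\le p\,q_R(\Delta)(1+\ord_Aa).
\]
Let $S$ be the integral closure of $A$ in a Galois closure of the fraction field
of $R$. It is a complete local domain, finite over $R$. The element $a$ is a
product of a fixed number of conjugates of $c$, all of the same order in $S$. By
the Izumi--Rees theorem \cite{Re}, there is a $C_1$ with
$\ord_S(uv)\le C_1(1+\ord_Su+\ord_Sv)$ for all non-zero $u,v\in S$. Hence
\[
 \ord_Aa\le\ord_Sa\le C_2(1+\ord_Sc)\le C_3(1+\ord_Rc),
\]
where the last step uses the Artin--Rees lemma, and $C_2$, $C_3$ do not depend
on $c$. The upper bound follows.

Now let $R$, and hence $\widehat R$, be reduced. For each minimal prime $\fp$ of
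$\widehat R$, choose $b\neq0$ with $b\fp=0$. By the existence of a test element
and Krull's intersection theorem, there is an $\fm$-primary parameter ideal
$\fq$ of $R$ with $b\notin(\fq\widehat R)^*$. Choose $r\in R$ with
$r\equiv b\pmod{\fq\widehat R}$, so that $r\notin\fq^*$. Choose $t$ with
$\fm^{tq}\subseteq\fq^{[q]}$ for all $q$. If $tq\le\ord_{\widehat R/\fp}(c)$,
then $cb^q\in\fq^{[q]}\widehat R$, and so $cr^q\in\fq^{[q]}$. This cannot happen
for $q=q_R(c)$. Thus $t\,q_R(c)\ge1+\ord_{\widehat R/\fp}(c)$, where $t$ does
not depend on $c$.
\end{proof}

\section{\sc Two counterexamples}

\begin{thm}\label{nonequi}
There is a reduced excellent local ring $R$ of characteristic $2$ and dimension
$5$, with a test element $c$, such that no power of $2$ is a test exponent for
$c$ and all ideals generated by systems of parameters.
\end{thm}

\begin{proof}
Let $k=\overline{\mathbb F}_2$. Consider the four-dimensional graded domain
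\[
 S=k[X,Y,Z,U,V]/\bigl(V(Z^4+XYZ^2+X^3Z+Y^3Z)+UX^2Y^2\bigr),
\]
with irrelevant ideal $\fn$. Put $I=(X^4,Y^4,Z^4)$, $A=S/(V-1)$ and $u=Y^3Z^3$.
Brenner and Monsky \cite{BM} proved that $u$ lies in the tight closure of $IA$
after $k[U]\setminus\{0\}$ is inverted, but that $\sigma u\notin(IA)^*$ for all
$\sigma\in k[U]\setminus\{0\}$. So there are a non-zero $c_0\in A$ and, for each
large $q$, a non-zero $\sigma_q\in k[U]$ with $c_0(\sigma_qu)^q\in I^{[q]}A$.

Lift $c_0$ and $\sigma_qu$ to homogeneous elements $c_1,r_q\in\fn$. After
multiplying $r_q$ by a power of $V$, we have $c_1r_q^q\in\fn I^{[q]}$. Moreover
$r_q\notin(IS_\fn)^*$. For otherwise, as homogeneous ideals are contracted from
$S_\fn$, some non-zero homogeneous $d$ would satisfy $dr_q^{q'}\in I^{[q']}$ for
all large $q'$; setting $V=1$ would give $\sigma_qu\in(IA)^*$. By the existence
of a test element and Krull's intersection theorem, there is an $N$, depending
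on $q$, such that $r_q$ is not in the tight closure in $S_\fn$ of the ideal
generated by
\[
 (a_1,\dots,a_5)=(X^4,Y^4,Z^4,U^N,V^N).
\]

Let $R$ be the localization of $S[w_1,\dots,w_5]/\fn(w_1,\dots,w_5)$ at its
irrelevant ideal. It is reduced, and its quotients by its two minimal primes are
$S_\fn$ and $k[w]_{(w)}$. The elements $a_i+w_i$ form a system of parameters;
let $\fq$ be the ideal that they generate. Reduction to $S_\fn$ shows that
$r_q\notin\fq^*$. On the other hand $c=c_1+w_1\in R^\circ$, and for suitable
$s_i\in\fn$ we have
\[
 cr_q^q=c_1r_q^q=\sum_is_ia_i^q=\sum_is_i(a_i+w_i)^q\in\fq^{[q]} .
\]
Here $q$ is arbitrarily large. The same relations hold when $c$ is multiplied by
a test element.
\end{proof}

The \emph{Frobenius closure} $\fa^F$ consists of the $r$ with $r^q\in\fa^{[q]}$
for some $q$. Katzman and Sharp asked whether each local ring has a $q$ with
$(\fq^F)^{[q]}=\fq^{[q]}$ for all parameter ideals $\fq$. For arbitrary ideals,
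Brenner \cite{Br} gave a counterexample in which the number of generators is
unbounded. We need one in which it is bounded. From now on $p$ is any prime and
$k=\overline{\mathbb F}_p$.

\begin{lem}\label{three}
There is a two-dimensional normal graded domain $S$, finitely generated over
$S_0=k$, with the following property. For each $e\ge1$, there are homogeneous
$a_1,a_2,a_3,r\in S$ of positive degree such that $a_1,a_2$ is a system of
parameters and $I=(a_1,a_2,a_3)$ satisfies
\[
 r^{p^e}\notin I^{[p^e]},\qquad r^{p^{e+1}}\in I^{[p^{e+1}]} .
\]
\end{lem}

\begin{proof}
Let $C$ be an ordinary smooth projective curve of genus $2$ over $k$; such curves
exist for every $p$ \cite{Mi}. Let $J$ be its Jacobian, let $F$ be its absolute
Frobenius, and put $\mathcal B=F_*\cO_C/\cO_C$. By Raynaud's theorem
\cite[\S4.1]{Ray}, the set $\Theta=\{L\in J:H^0(\mathcal B\otimes L)\ne0\}$ is
the support of a non-zero effective divisor on $J$. Hence
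$Z_e=\bigcup_{i=0}^e[p^i]^{-1}\Theta$ has pure dimension $1$.

Suppose that $Z_e=Z_{e-1}$. Then $[p]^{-1}Z_e\subseteq Z_e$, so $Z_e$ contains a
coset of $J(k)[p^n]$ for each $n$. The closed sets
$\{L:L+J(k)[p^n]\subseteq Z_e\}$ are non-empty and decreasing, so $Z_e$ contains
a coset of $J(k)[p^\infty]$. This group is dense because $J$ is ordinary, and we
have a contradiction. Therefore $Z_e\setminus Z_{e-1}$ is infinite, and contains
an $L$ with $L^{p^{e+1}}\not\cong\cO_C$.

For $0\le i\le e$, the Frobenius map $H^1(L^{p^i})\to H^1(L^{p^{i+1}})$ is a
semilinear map between one-dimensional spaces, and its kernel is
$H^0(\mathcal B\otimes L^{p^i})$. So it is bijective for $i<e$ and zero for
$i=e$. Thus a non-zero $\xi\in H^1(L)$ is killed by $F^{e+1}$ but not by $F^e$.

Fix a line bundle $\cO(1)$ of degree $5$ on $C$, independently of $e$, and put
$S=\bigoplus_{n\ge0}H^0(\cO(n))$. The rank two bundle $L^{-1}(1)\oplus L(1)$ is
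globally generated, and so is generated by three sections. The kernel of the
resulting surjection from $\cO^3$ is $\cO(-2)$. Dualizing and twisting, we get
an exact sequence
\[
 0\longrightarrow L\oplus L^{-1}\longrightarrow\cO(1)^3
 \xrightarrow{(a_1,a_2,a_3)}\cO(3)\longrightarrow0 .
\]
After a linear change, $a_1$ and $a_2$ have no common zero. Since
$H^1(\cO(1))=0$, the connecting map sends some $r\in S_3$ to $(\xi,0)$. Pulling
the sequence back by $F^i$ shows that $r^{p^i}\in I^{[p^i]}$ if and only if $F^i$
kills $\xi$.
\end{proof}

\begin{thm}\label{fte}
There is a five-dimensional normal local domain $R$, essentially of finite type
over $\overline{\mathbb F}_p$, such that no $q$ satisfies
$(\fq^F)^{[q]}=\fq^{[q]}$ for all ideals $\fq$ generated by systems of
parameters.
\end{thm}

\begin{proof}
Let $E$ be an ordinary elliptic curve over $k$. Let $T$ be the section ring of an
external product of ample line bundles on $E\times\mathbb P^1$, and let $\fn$ be
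its irrelevant ideal. Then $T$ is a normal domain of dimension $3$. By the
K\"unneth formula, $H^2_\fn(T)=H^1(E,\cO_E)=k\zeta$, and Frobenius acts
bijectively on this module.

Let $t_1,t_2,t_3$ be a homogeneous system of parameters for $T$. By normality,
$t_1,t_2$ is a regular sequence. Hence $T_q=T/(t_1^q,t_2^q)$ is identified, by
$u\mapsto[u/(t_1t_2)^q]$, with the annihilator of $(t_1^q,t_2^q)$ in
$H^2_{(t_1,t_2)}(T)$. Also, the $\fn$-torsion submodule of $H^2_{(t_1,t_2)}(T)$
is $H^2_\fn(T)$, compatibly with Frobenius. Write $\zeta=[\sigma/t_1t_2]$. It
follows that $H^0_\fn(T_q)=k\sigma^q\neq0$ for every $q$. So
$\overline T_q=T_q/k\sigma^q$ is Cohen--Macaulay of dimension $1$.

Take $S$ as in Lemma \ref{three}, and let $R$ be the localization of
$S\otimes_kT$ at its irrelevant ideal. It is a normal domain of dimension $5$,
because $k$ is algebraically closed. Given $e$, take $I=(a_1,a_2,a_3)$ and $r$
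from that lemma. The ideal
\[
 \fq=(t_1,t_2,a_1,a_2,a_3+t_3)R
\]
is generated by a system of parameters. Consider the exact sequence
\[
 0\longrightarrow S\xrightarrow{\ \sigma^q\ }S\otimes_kT_q
 \longrightarrow S\otimes_k\overline T_q\longrightarrow0,
\]
in which $\fn$ acts as zero on the first term. After localization, the last term
is Cohen--Macaulay, and $a_1^q,a_2^q,a_3^q+t_3^q$ is a system of parameters for
it, hence a regular sequence on it. Reducing modulo these elements, we find that
multiplication by $\sigma^q$ embeds $S/I^{[q]}$ in $R/\fq^{[q]}$. Thus
$(r\sigma)^q\in\fq^{[q]}$ if and only if $r^q\in I^{[q]}$. Therefore
$r\sigma\in\fq^F$, but $(r\sigma)^{p^e}\notin\fq^{[p^e]}$. Since $e$ is
arbitrary, the theorem follows.
\end{proof}

\end{document}
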